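\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The general Cwikel--Lieb--Rozenblum inequality\\ beyond Lieb's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The general Cwikel--Lieb--Rozenblum (CLR) inequality, in the form proved by
Molchanov and Vainberg, requires a Markov generator and a convex test function.
We prove a trace inequality that implies it, holds for arbitrary non-negative
operators, and admits a strictly larger class of test functions. This class is
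optimal. For the Euclidean Laplacian a second argument enlarges the class
further. We obtain a better CLR constant than was known in every dimension
$d\ge3$, also for matrix-valued potentials. The ratio to the semiclassical
constant drops from Lieb's $6.869$ to $6.089$ for $d=3$, from $6.034$ to $4.911$
for $d=4$, and from $5.343$ to $e^2/2<3.695$ as $d\to\infty$.
\end{abstract}

\section{Previous results}

Let $H\ge0$ be self-adjoint on $L^2(X,\mu)$, let $W\ge0$ be a function, and let
$N_0$ be the number of non-positive eigenvalues of $H-W$. The main theorem of
Molchanov and Vainberg \cite[Theorem 2.1]{MV} goes back to Lieb \cite{L},
Daubechies \cite{D} and Rozenblum--Solomyak \cite{RS}. It assumes that $e^{-tH}$
is the transition semigroup of a Markov process on a metric space, with a
continuous density satisfying $p_0(t,x,x)\le\pi(t)$, where $\pi$ is integrable
at infinity. For convex $G\ge0$ of polynomial growth with $G(0)=0$, it states
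that
\begin{equation}\label{MV}
N_0\le\frac1{g(1)}\int_0^\infty\frac{\pi(t)}t\int_XG(tW(x))\,d\mu(x)\,dt,
\qquad g(z)=\int_0^\infty G(y)e^{-yz}\frac{dy}y .
\end{equation}
With an extra factor $W(x)^\gamma$, the same integral bounds the moment
$\sum|E_i|^\gamma$ of the negative eigenvalues.

The standard test of such a theorem is the constant it gives for $-\Delta$ on
$\R^d$. Put
\[
L^{\rm cl}_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)},
\]
and for $d\ge3$ let $R_d$ be the best constant in
$N_0\le R_d\,L^{\rm cl}_{0,d}\int W^{d/2}dx$. To my knowledge, the best previous
results are as follows.
\begin{itemize}
\item For $d=3,4$ they are Lieb's bounds $R_3\le6.86924$ and $R_4\le6.03398$,
obtained by optimizing \eqref{MV}.
\item For $d\ge5$ they are due to Carvalho Corso and Ried \cite{CR}, who found
the optimum of the method of Hundertmark, Kunstmann, Ried and Vugalter
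\cite{HKRV}. Their bounds decrease from $5.88812$ at $d=5$ to $5.34282$ as
$d\to\infty$.
\item The method of \cite{HKRV,CR} also covers matrix-valued potentials. There it
gives $7.51651$ for $d=3$ and $6.28319$ for $d=4$, improving on Frank, Lieb and
Seiringer \cite{FLS}. Abstract CLR bounds without the Markov property, with
larger constants, were proved by Frank \cite{F}, building on work of Rumin.
\end{itemize}
The recent sharp one-dimensional Lieb--Thirring inequalities \cite{ReS,O} concern
moments $\gamma>1/2$ and do not cover the counting problem.

\section{New results}

\subsection*{Notation}
Let $H\ge0$ and $W\ge0$ be self-adjoint operators on a separable Hilbert space,
with $\ker H=\{0\}$. Let $h$ and $w$ be their quadratic forms, with
$w[u]=\infty$ outside the form domain of $W$. The Birman--Schwinger numbers are
\[
\lambda_k=\lambda_k(H,W)=\sup_{\substack{\cL\subset D(H^{1/2})\\ \dim\cL=k}}\
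\inf_{0\ne u\in\cL}\frac{w[u]}{h[u]}\in[0,\infty].
\]
They are the eigenvalues of $H^{-1/2}WH^{-1/2}$ when that operator is compact.
From now on $N_0=N_0(H,W)$ is the supremum of the dimensions of subspaces of
$D(H^{1/2})$ on which $h\le w$. It bounds the number of non-positive eigenvalues
of any form sum $H+V$ with $V\ge-W$, and $\lambda_k\ge1$ for $k\le N_0$.

For an orthogonal projection $P$ and a Borel function $f\ge0$ we write
$\Tr Pf(H)P=\sum_j\|f(H)^{1/2}e_j\|^2\in[0,\infty]$, where $(e_j)$ is an
orthonormal basis of the range of $P$. This quantity is additive, monotone, and
continuous under increasing limits, both in $P$ and in $f$.

For $i=1,2$ let $\cF_i$ be the class of functions, finite on $[0,\infty)$, of the
form
\begin{equation}\label{class}
F(\lambda)=\int_0^\lambda\varphi(1/r)\,dr,\qquad
\varphi(z)=\int_{[0,\infty)}(1-az)_+^i\,\nu(da),
\end{equation}
where $\nu\neq0$ is a positive measure. The choice $\nu=\delta_1$ gives functions
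$F_1,F_2$ which vanish on $[0,1]$ and satisfy
\[
F_1(\lambda)=\lambda-1-\log\lambda,\qquad
F_2(\lambda)=\lambda-\lambda^{-1}-2\log\lambda\qquad(\lambda\ge1).
\]
A smooth $\varphi\ge0$ that is bounded at infinity has the form \eqref{class}
with $i=2$ if and only if $\varphi'''\le0$, because in that case
\begin{equation}\label{taylor}
\varphi(z)=\varphi(\infty)+\frac12\int_0^\infty(1-z/b)_+^2\,b^2\,
\bigl(-\varphi'''(b)\bigr)\,db .
\end{equation}
Similarly, $i=1$ corresponds to $\varphi''\ge0$. We will see that the convex
functions $G$ in \eqref{MV} correspond to \emph{completely monotone} $\varphi$,
which is a much stronger condition than either of these.

\subsection*{Arbitrary operators}

\begin{theorem}\label{A}
{\rm(a)} Let $P_s=\one_{(s,\infty)}(W)$. For all $H,W$ as above and all
$F\in\cF_2$,
\begin{equation}\label{main}
F(1)\,N_0\le\sum_kF(\lambda_k)\le
\int_0^\infty\Tr P_s\,H^{-1}\varphi(H/s)\,P_s\,ds .
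\end{equation}
{\rm(b)} The class $\cF_2$ is optimal. If $\varphi\in C^3(0,\infty)$ and the
second inequality in \eqref{main} holds with
$F(\lambda)=\int_0^\lambda\varphi(1/r)\,dr$ for all positive definite $2\times2$
matrices, then $\varphi'''\le0$.
\end{theorem}

If $W=\sum_jw_j\Pi_j$ has finite spectrum, with spectral projections $\Pi_j$, the
right side of \eqref{main} equals
\begin{equation}\label{simple}
\sum_j\Tr\Pi_j\,F(w_jH^{-1})\,\Pi_j .
\end{equation}
For a Fourier multiplier $H=T(-i\nabla)$ and a function $W$, it is the
phase-space integral $(2\pi)^{-d}\iint F(W(x)/T(\xi))\,dx\,d\xi$.

In the next two corollaries $H$ acts on $L^2(X,\mu)$ with $\mu$ $\sigma$-finite,
and $W\ge0$ is a measurable function. The semigroup need not preserve positivity.

\begin{corollary}\label{heat}
Suppose that $\Tr\one_\Omega e^{-tH}\one_\Omega\le\int_\Omega\pi(t,x)\,d\mu(x)$
for all measurable $\Omega$ and all $t>0$. Let $G$ be non-decreasing with
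$G(0)=0$, define $g$ as in \eqref{MV}, and let $F\in\cF_2$ satisfy
$F(\lambda)\le g(1/\lambda)$ for all $\lambda>0$. Then
\begin{equation}\label{heatG}
N_0\le\frac1{F(1)}\int_0^\infty\!\!\int_X\frac{\pi(t,x)}t\,G(tW(x))\,d\mu(x)\,dt .
\end{equation}
With an extra factor $W(x)^\gamma$, the right side bounds $\sum|E_i|^\gamma$.
One may take $F(\lambda)=g(1/\lambda)$ for every $G$ allowed in \eqref{MV}, and
also for the non-convex functions $G_r(y)=(3y-2r)\one_{\{y>r\}}$, $r>0$. The
latter give
\begin{equation}\label{heatr}
N_0\le\frac1{c(r)}\int_X\int_{r/W(x)}^\infty\pi(t,x)
\Bigl(3W(x)-\frac{2r}t\Bigr)dt\,d\mu(x),\qquad
c(r)=3e^{-r}-2r\int_r^\infty\frac{e^{-y}}y\,dy .
\end{equation}
\end{corollary}

So \cite[Theorem 2.1]{MV} is a special case of Corollary \ref{heat}. Moreover,
\[
(y-\sigma)_+=\sigma^3\int_\sigma^\infty G_r(y)\,r^{-4}\,dr\qquad(\sigma>0).
\]
Hence every bound \eqref{MV} is a weighted mean of the bounds \eqref{heatr}, or a
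limit of such means, and the infimum of \eqref{heatr} over $r$ is never worse.
For $\pi=(4\pi t)^{-3/2}$ and $r=1/3$ it gives $6.729$ in place of $6.869$. By
the diamagnetic inequality, this applies to magnetic Laplacians on $\R^3$.

A bound on the spectral function gives more. For $p>1$ define
\[
C_p^{(2)}=\min_{\lambda>1}\frac{2\lambda^p}{p(p^2-1)F_2(\lambda)},\qquad
C_p^{(1)}=\min_{\lambda>1}\frac{\lambda^p}{p(p-1)F_1(\lambda)} .
\]

\begin{corollary}\label{power}
Let $p>1$. Suppose that
$\Tr\one_\Omega\one_{[0,E]}(H)\one_\Omega\le\kappa E^p\mu(\Omega)$ for all
measurable $\Omega$ and all $E>0$. Then
$N_0\le C^{(2)}_p\,\kappa\int_XW^p\,d\mu$.
\end{corollary}

This applies to $(-\Delta)^s$ on $\R^d$ for every $0<s<d/2$, with $p=d/(2s)$ and
$\kappa=L^{\rm cl}_{0,d}$.

\subsection*{The Laplacian}

By Theorem \ref{A}(b), inequality \eqref{main} does not extend to $\cF_1$ for
general operators. For the Laplacian it does.

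\begin{theorem}\label{B}
Let $d,q\ge1$, $m\ge0$, and $H=-\Delta+m$ on $L^2(\R^d;\mathbb C^q)$. Let
$W(x)\ge0$ be a measurable $q\times q$ matrix function. Then for all $F\in\cF_1$,
\begin{equation}\label{euclid}
\sum_kF(\lambda_k)\le\iint_{\R^d\times\R^d}
\tr F\Bigl(\frac{W(x)}{|\xi|^2+m}\Bigr)\frac{dx\,d\xi}{(2\pi)^d}.
\end{equation}
\end{theorem}

\begin{corollary}\label{CLR}
For $-\Delta-W$ on $L^2(\R^d;\mathbb C^q)$ with $d\ge3$ and any $q$,
\[
N_0\le C^{(1)}_{d/2}\,L^{\rm cl}_{0,d}\int_{\R^d}\tr W^{d/2}\,dx .
\]
In particular $N_0\le0.1029\int\tr W^{3/2}dx$ for $d=3$. For $d\ge1$, $\gamma>0$
and $p=\gamma+d/2>1$, we have
$\sum|E_i|^\gamma\le C^{(1)}_pL^{\rm cl}_{\gamma,d}\int\tr W^p\,dx$.
\end{corollary}

The table compares upper bounds for the ratio to the semiclassical constant.
\begin{center}
\begin{tabular}{l|ccccc}
$d$ (or $2p$)&3&4&5&6&$\to\infty$\\ \hline
previous, scalar potentials \cite{L,CR}&6.869&6.034&5.888&5.703&5.343\\
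previous, matrix potentials \cite{CR}&7.517&6.283&5.888&5.703&5.343\\
Corollary \ref{power}, general operators&6.366&5.270&4.928&4.769&4.464\\
Corollary \ref{CLR}, scalar or matrix potentials
&\bf6.089&\bf4.911&\bf4.511&\bf4.308&\bf3.695
\end{tabular}
\end{center}
I do not claim that these constants are sharp. For $d=3$ the Sobolev inequality
gives the lower bound $R_3\ge8/\sqrt3\approx4.619$.

\subsection*{Related ideas}
Lemma \ref{matrix} below is a multiplicative counterpart of a recent inequality
of Kumar and Meka \cite[Theorem 9]{KM}. They show that
$\Tr f(A+B)\le\sum_{i,j}|\ip{u_i}{v_j}|^2f(a_i+b_j)$ when $f''$ is convex, where
$(a_i,u_i)$ and $(b_j,v_j)$ are the eigenpairs of the Hermitian matrices $A$ and
$B$. The same fourth-order condition occurs in Hein\"avaara's comparison of
classical and free convolution \cite{He}. Neither result is used here.

The proof of Theorem \ref{B} follows the strategy of Stubbe \cite{S}, who derived
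monotonicity of $\hbar^d\sum E_i^2$ in $\hbar$ from the commutator sum rules of
Harrell and Stubbe \cite{HS}. The new step is to prove a sum rule for a
one-parameter family of Birman--Schwinger problems and to integrate it over the
parameter.

\section{Proof of Theorem \ref{A}}

For $s,E>0$ put $f_s(E)=E^{-1}(1-E/s)_+^2$. This function is non-increasing in
$E$ and vanishes for $E\ge s$.

\begin{lemma}\label{matrix}
For matrices $A>0$ and $B\ge0$,
\[
\Tr F_2(A^{-1/2}BA^{-1/2})\le\int_0^\infty\Tr\one_{(s,\infty)}(B)\,f_s(A)\,ds .
\]
\end{lemma}

\begin{proof}
We truncate both matrices at the same level $s>0$:
\[
A_s=\min(A,s),\qquad B_s=\min(B,s),\qquad K_s=A_s^{-1/2}B_sA_s^{-1/2},\qquad
\Theta(s)=\Tr F_2(K_s).
\]
For small $s$ we have $A_s=s$, so $K_s\le1$ and $\Theta(s)=0$. For large $s$,
$\Theta(s)$ is the left side of the lemma. Since $F_2\in C^1$, the function
$\Theta$ is continuous and piecewise $C^1$.

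Fix $s$ outside the spectra of $A$ and $B$. Then
$\partial_sB_s=P:=\one_{(s,\infty)}(B)$ and
$\partial_sA_s=Q:=\one_{(s,\infty)}(A)$. As $Q$ commutes with $A_s$,
\[
\partial_sK_s=A_s^{-1/2}PA_s^{-1/2}-\tfrac12\bigl(QA_s^{-1}K_s+K_sQA_s^{-1}\bigr).
\]
Let $(e_k)$ be an orthonormal eigenbasis of $K_s$ with eigenvalues $\theta_k\ge0$,
and put $u_k=A_s^{-1/2}e_k$. Then $B_su_k=\theta_kA_su_k$ and
$\sum_ku_ku_k^*=A_s^{-1}$. Since $F_2'(\theta)=(1-1/\theta)_+^2$,
\[
\Theta'(s)=\sum_kF_2'(\theta_k)\bigl(\|Pu_k\|^2-\theta_k\|Qu_k\|^2\bigr)
\le\sum_{\theta_k>1}(1-\theta_k^{-1})^2\|Pu_k\|^2 .
\]
Apply $P$ to the eigenvalue equation and use $PB_s=sP$. This gives
$sPu_k=\theta_kPA_su_k$, that is,
\[
(1-\theta_k^{-1})Pu_k=P(1-A_s/s)u_k\qquad(\theta_k>0).
\]
Therefore
\[
\Theta'(s)\le\sum_k\|P(1-A_s/s)u_k\|^2=\Tr P\,(1-A_s/s)^2A_s^{-1}=\Tr Pf_s(A).
\]
Integrating over $s$ proves the lemma.
\end{proof}

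\begin{proof}[Proof of Theorem \ref{A}(a)]
The first inequality holds because $F$ is non-negative and non-decreasing. We
prove the second one first for $F=F_2$, when $H^{-1}\varphi(H/s)=f_s(H)$.

Only the $\lambda_j>1$ contribute. Fix $k$ with $\lambda_k>1$, and numbers
$1<c_j<\lambda_j$ for $j\le k$. Choose subspaces $\cL_j\subset D(H^{1/2})$ of
dimension $j$ such that $w>c_jh$ on $\cL_j\setminus\{0\}$. The operators
\[
W_n=\min\bigl(n,2^{-n}\lfloor2^nW\rfloor\bigr),\qquad
H_n=\min\bigl(n,2^{-n}(\lfloor2^nH\rfloor+1)\bigr)
\]
have finite spectrum. They satisfy $W_n\uparrow W$, $H_n\ge2^{-n}$ and
$\min(n,H)\le H_n\le H+2^{-n}$.

On the unit sphere of $\cL_j$, the continuous functions
$\ip u{W_nu}-c_j(h[u]+2^{-n})$ increase to a strictly positive (possibly
infinite) limit. By compactness they are positive on the whole sphere for large
$n$. So we can fix $n$ such that
\begin{equation}\label{dini}
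\ip u{W_nu}>c_j\ip u{H_nu}\qquad(0\ne u\in\cL_j,\ j\le k).
\end{equation}

Let $\cM_1$ be the smallest $W_n$-invariant subspace containing
$\cL_1,\dots,\cL_k$, and let $\cM$ be the smallest $H_n$-invariant subspace
containing $\cM_1$. Both are finite-dimensional. On $\cM$ let $A=H_n|_\cM$, and
let $B$ equal $W_n$ on $\cM_1$ and $0$ on $\cM\ominus\cM_1$. By \eqref{dini}, the
$j$-th largest eigenvalue of $A^{-1/2}BA^{-1/2}$ exceeds $c_j$.

For $s>0$ we have $\one_{(s,\infty)}(B)\le\one_{(s,\infty)}(W_n)\le P_s$, and the
first projection vanishes if $s\ge n$. For $s<n$ we have
$f_s(H_n)\le f_s(\min(n,H))=f_s(H)$. Lemma \ref{matrix} therefore gives
\[
\sum_{j\le k}F_2(c_j)\le\int_0^\infty\Tr P_sf_s(H)P_s\,ds .
\]
Let $c_j\uparrow\lambda_j$ and take the supremum over $k$. This proves
\eqref{main} for $F_2$.

For $a>0$, apply this result to the pair $(aH,W)$ and multiply by $a$. We obtain
\eqref{main} for $\varphi(z)=(1-az)_+^2$ and $F(\lambda)=aF_2(\lambda/a)$. The
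case $a=0$ follows by monotone convergence. Integration against $\nu(da)$ gives
the general case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(b)]
Fix $\lambda>0$ and put $f(u)=F(\lambda e^u)$. Take $H=e^{\varepsilon\sigma_3}$
and $W=\lambda e^{\varepsilon\sigma_1}$, where $\sigma_1,\sigma_3$ are Pauli
matrices. The trace and determinant of $H^{-1}W$ show that its eigenvalues are
$\lambda e^{\pm\theta}$, where $\cosh\theta=\cosh^2\varepsilon$. All squared
overlaps between the eigenvectors of $H$ and those of $W$ equal $1/2$. By
\eqref{simple}, the inequality reads
\[
f(\theta)+f(-\theta)\le f(0)+\tfrac12\bigl(f(2\varepsilon)+f(-2\varepsilon)\bigr).
\]
Define $\psi$ by $\psi(\cosh u-1)=\frac12(f(u)+f(-u))$, and put
$y=\cosh2\varepsilon-1$. The inequality becomes $2\psi(y/2)\le\psi(0)+\psi(y)$.
By Taylor's formula,
\[
\psi(y)=f(0)+f''(0)\,y+\tfrac16\bigl(f^{(4)}(0)-f''(0)\bigr)y^2+o(y^2).
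\]
Letting $\varepsilon\to0$ gives
$0\le f^{(4)}(0)-f''(0)=-\lambda^{-2}\varphi'''(1/\lambda)$.
\end{proof}

\section{Proofs of Corollaries \ref{heat} and \ref{power}}

\begin{proof}[Proof of Corollary \ref{heat}]
For $v,E>0$ we have $F(v/E)\le g(E/v)=\int_0^\infty G(tv)e^{-tE}\,dt/t$. So for a
simple function $W=\sum w_j\one_{\Omega_j}$, the expression \eqref{simple} is at
most
\[
\sum_j\int_0^\infty G(tw_j)\Tr\one_{\Omega_j}e^{-tH}\one_{\Omega_j}\frac{dt}t
\le\int_0^\infty\!\!\int_X\frac{\pi(t,x)}t\,G(tW(x))\,d\mu\,dt .
\]
For general $W$ take simple functions $W_n\uparrow W$. The right side of
\eqref{main} for $W_n$ increases to that for $W$, and $G(tW_n)\le G(tW)$. This
proves \eqref{heatG}. The moment bound follows as in \cite{MV} from
\[
\sum|E_i|^\gamma\le\gamma\int_0^\infty E^{\gamma-1}N_0\bigl(H,(W-E)_+\bigr)\,dE,
\qquad G\bigl(t(W-E)_+\bigr)\le G(tW)\one_{\{E<W\}} .
\]

Now let $F(\lambda)=g(1/\lambda)=\int_0^\infty G(\lambda y)e^{-y}\,dy/y$. A convex
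$G\ge0$ with $G(0)=0$ has the form
$G(y)=\int_{[0,\infty)}(y-\sigma)_+\,\rho(d\sigma)$ with $\rho\ge0$. Then
\[
\varphi(z)=F'(1/z)=\int e^{-\sigma z}\rho(d\sigma)
\]
is completely monotone. For $G=G_r$ we find
\[
F(\lambda)=3\lambda e^{-r/\lambda}-2r\int_{r/\lambda}^\infty\frac{e^{-y}}y\,dy,
\qquad\varphi(z)=(3+rz)e^{-rz},\qquad\varphi'''(z)=-r^4ze^{-rz}.
\]
In both cases $F(0+)=0$, and \eqref{taylor} shows that $F\in\cF_2$. The second
case gives \eqref{heatr}.
\end{proof}

The assumptions of \cite{MV} imply those of Corollary \ref{heat}. Indeed, under
those assumptions
\[
\Tr\one_\Omega e^{-tH}\one_\Omega=\int_\Omega\int_Xp_0(t/2,x,y)^2\,d\mu(y)\,d\mu(x)
=\int_\Omega p_0(t,x,x)\,d\mu\le\pi(t)\mu(\Omega).
\]
A unit vector $u\in\ker H$ would satisfy $\|\one_\Omega u\|^2\le\pi(t)\mu(\Omega)$
for all $t$ and $\Omega$. This is impossible because $\inf_t\pi(t)=0$.

\begin{proof}[Proof of Corollary \ref{power}]
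Since $f_s$ is non-increasing, the hypothesis gives
\[
\Tr\one_\Omega f_s(H)\one_\Omega\le\kappa\,\mu(\Omega)\int_0^sf_s(E)\,pE^{p-1}dE
=\frac{2\kappa}{p(p^2-1)}\,p\,s^{p-1}\mu(\Omega).
\]
Apply \eqref{main} to the pair $(H,\lambda W)$, whose first $N_0(H,W)$
Birman--Schwinger numbers are at least $\lambda$. With $\Omega=\{\lambda W>s\}$
we obtain
\[
F_2(\lambda)\,N_0\le\frac{2\kappa\lambda^p}{p(p^2-1)}\int_XW^p\,d\mu .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{B} and Corollary \ref{CLR}}

It suffices to treat $F=F_1$. The general case follows as before, by replacing
$W$ with $W/a$, multiplying by $a$ and integrating against $\nu(da)$. In
Steps 1--4 we assume that $m>0$ and that $W$ is bounded with compact support. We
write $T=-\Delta$.

\subsection*{Step 1. A sum rule}
For $E>0$ put $R=R_E=(T+E)^{-1}$ and
\[
M=M_E=R^{1/2}(W+E-m)R^{1/2}-1=R^{1/2}WR^{1/2}-(T+m)R .
\]
The operator $R^{1/2}WR^{1/2}$ is compact, and $(T+m)R\ge\min(1,m/E)$. So the
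positive spectrum of $M$ consists of finitely many eigenvalues $t_1,\dots,t_N$,
with orthonormal eigenvectors $e_k$, and
\begin{equation}\label{tk}
0<t_k\le\|W\|_\infty/E .
\end{equation}
The number $N$ is the maximal dimension of a subspace of $H^1$ on which the form
of $W-T-m$ is positive definite. Hence $N$ does not depend on $E$. We claim that
\begin{equation}\label{sumrule}
\frac d2\sum_{k=1}^N\frac{t_k^2}{1+t_k}\ip{e_k}{Re_k}\le2\Tr M_+R-2E\Tr M_+R^2 .
\end{equation}

Put $u_k=R^{1/2}e_k$. The eigenvalue equation becomes
\begin{equation}\label{eig}
(W+E-m)u_k=(1+t_k)(T+E)u_k .
\end{equation}
Equivalently, $u_k=(1+t_k)^{-1}(T+\beta_k)^{-1}Wu_k$ with
$\beta_k=(t_kE+m)/(1+t_k)>0$. Since $Wu_k\in L^2$ has compact support, taking
Fourier transforms shows that $u_k$ and $x_ju_k$ belong to $H^2$. For
$j=1,\dots,d$ define
\[
v_{jk}=(1+t_k)^{-1}(T+E)^{1/2}\,x_ju_k .
\]
From \eqref{eig} and $x_jTu=T(x_ju)+2\partial_ju$ we get
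\[
(M+1)v_{jk}=R^{1/2}x_j(T+E)u_k=(1+t_k)v_{jk}+2R^{1/2}\partial_ju_k .
\]
Thus $(t_k-M)v_{jk}=-2R^{1/2}\partial_ju_k$. Using
$2\operatorname{Re}\ip{x_ju}{\partial_ju}=-\|u\|^2$ and $TR^2=R-ER^2$, we obtain
\begin{equation}\label{two}
\ip{v_{jk}}{(t_k-M)v_{jk}}=\frac{\ip{e_k}{Re_k}}{1+t_k},\qquad
\sum_{j=1}^d\|(t_k-M)v_{jk}\|^2=4\ip{e_k}{(R-ER^2)e_k}.
\end{equation}
Equation \eqref{eig} also gives
\[
\ip{e_l}{v_{jk}}=\frac{\ip{(W+E-m)u_l}{x_ju_k}}{(1+t_k)(1+t_l)} .
\]
Since $W$ commutes with $x_j$, the modulus of this number is symmetric in $k$ and
$l$.

Now consider
\[
\Sigma=\sum_{j,k}\Bigl(t_k\|(t_k-M)v_{jk}\|^2-t_k^2\ip{v_{jk}}{(t_k-M)v_{jk}}\Bigr)
=\sum_{j,k}t_k\ip{v_{jk}}{(t_k-M)(-M)v_{jk}} .
\]
On the spectral subspace $\{M\le0\}$, the operator $(t_k-M)(-M)$ is non-negative.
The subspace $\{M>0\}$ contributes
\[
-\sum_{j,k,l}t_kt_l(t_k-t_l)\,|\ip{e_l}{v_{jk}}|^2,
\]
which vanishes by antisymmetry in $k,l$. Hence $\Sigma\ge0$. By \eqref{two}, this
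is \eqref{sumrule}.

\subsection*{Step 2. Integration over $E$}
Define
\[
\Phi(E)=\sum_{k=1}^N\bigl(t_k-\log(1+t_k)\bigr),\qquad S(E)=\sum_{k=1}^Nt_k .
\]
The family $M_E$ is norm-analytic, its positive eigenvalues are isolated, and
their number is constant. By analytic perturbation theory \cite[Chapter VII]{K},
$\Phi$ and $S$ are smooth on $(0,\infty)$.

For $\tilde E>0$ we have $M_{\tilde E}=DM_ED$ with
$D=((T+E)R_{\tilde E})^{1/2}$. Hence $\partial_EM=-\frac12(RM+MR)$, and the
Feynman--Hellmann formula gives
\[
\Phi'(E)=-\sum_k\frac{t_k^2}{1+t_k}\ip{e_k}{Re_k},\qquad S'(E)=-\Tr M_+R .
\]
Moreover $M_{\tilde E}\le D(M_E)_+D$, so by the min-max principle
\[
S(\tilde E)\le\Tr\,(M_E)_+(T+E)R_{\tilde E}.
\]
Both sides are smooth in $\tilde E$ and agree at $\tilde E=E$. Comparing second
derivatives at that point gives
\[
S''(E)\le2\Tr M_+R^2 .
\]

The sum rule \eqref{sumrule} therefore implies
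$-\frac d2\Phi'\le-2S'-ES''$. This says that the function
\[
J(E)=\tfrac d2\,\Phi(E)-S(E)-ES'(E)
\]
is non-decreasing. We have $0\le\Phi\le S$ and $|ES'|\le S$, and $S(E)\to0$ as
$E\to\infty$ by \eqref{tk}. Thus $J(\infty)=0$, and so $J(m)\le0$.

At $E=m$ we have $M=K-1$, where $K=(T+m)^{-1/2}W(T+m)^{-1/2}$. The inequality
$J(m)\le0$ reads
\begin{equation}\label{universal}
\frac d2\Tr F_1(K)\le\Tr\,(K-1)_+\,T(T+m)^{-1}.
\end{equation}

\subsection*{Step 3. Monotonicity in the semiclassical parameter}
For $\alpha>0$ let
\[
K_\alpha=(\alpha T+m)^{-1/2}W(\alpha T+m)^{-1/2},\qquad
\Psi(\alpha)=\Tr F_1(K_\alpha).
\]
The operators $K_\alpha$ are compact and form a norm-analytic family, with
$\alpha\,\partial_\alpha K_\alpha=-\frac12(YK_\alpha+K_\alpha Y)$ for
$Y=\alpha T(\alpha T+m)^{-1}$. The function $F_1$ is $C^1$ and vanishes on
$[0,1]$. So locally only finitely many analytic eigenvalue branches contribute to
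$\Psi$, and $\Psi\in C^1$. Since $\lambda F_1'(\lambda)=(\lambda-1)_+$,
\[
-\alpha\Psi'(\alpha)=\Tr\,(K_\alpha-1)_+Y\ge\frac d2\,\Psi(\alpha).
\]
The last inequality is \eqref{universal} applied to $W/\alpha$ and $m/\alpha$.
Hence $\alpha^{d/2}\Psi(\alpha)$ is non-increasing, and
\begin{equation}\label{mono}
\sum_kF_1(\lambda_k)=\Psi(1)\le\lim_{\alpha\downarrow0}\alpha^{d/2}\Psi(\alpha).
\end{equation}

\subsection*{Step 4. The semiclassical limit}
Suppose in addition that $W$ is constant on each cube of a grid of side $\ell$.
Let $n_\alpha(\lambda)$ be the number of eigenvalues of $K_\alpha$ above
$\lambda$. It equals the number of negative eigenvalues of
$\alpha T+m-W/\lambda$, and it vanishes for $\lambda\ge\|W\|_\infty/m$. We have
$\Psi(\alpha)=\int_1^\infty F_1'(\lambda)\,n_\alpha(\lambda)\,d\lambda$.

Neumann bracketing bounds $n_\alpha(\lambda)$ by a sum over the finitely many
cubes where $W\ne0$. An eigenvalue $v$ of $W$ on such a cube contributes
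\[
\#\Bigl\{k\in\mathbb N_0^d:\frac{\alpha\pi^2|k|^2}{\ell^2}<\frac v\lambda-m\Bigr\}
\le\frac{\omega_d}{2^d}
\Bigl(\frac\ell{\pi\sqrt\alpha}\Bigl(\frac v\lambda-m\Bigr)_+^{1/2}+\sqrt d\Bigr)^d,
\]
where $\omega_d$ is the volume of the unit ball. By dominated convergence, the
limit in \eqref{mono} is at most
\[
\frac{\omega_d}{(2\pi)^d}\int_1^\infty F_1'(\lambda)
\int_{\R^d}\tr\Bigl(\frac{W(x)}\lambda-m\Bigr)_+^{d/2}dx\,d\lambda .
\]
This equals the right side of \eqref{euclid}, because
$\omega_d(v/\lambda-m)_+^{d/2}$ is the volume of
$\{\xi:v/(|\xi|^2+m)>\lambda\}$.

\subsection*{Step 5. General $W$ and $m$}
Let $W$ be bounded with compact support, and let $m>0$. The averages $W_n$ of $W$
over dyadic cubes of side $2^{-n}$ are uniformly bounded, are supported in a fixed
compact set, and converge to $W$ almost everywhere. So the right sides of
\eqref{euclid} converge. The forms of $W_n$ converge on every finite-dimensional
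subspace of $H^1$, so $\lambda_k(H,W)\le\liminf_n\lambda_k(H,W_n)$. Fatou's lemma
gives \eqref{euclid} for $W$.

For arbitrary $W$ and $m\ge0$, use $W_n=W\one_{\{|x|\le n,\ \|W(x)\|\le n\}}$ and
$m_n=m+1/n$. This can only decrease the right side of \eqref{euclid}. By the
compactness argument used for \eqref{dini},
$\lambda_k(T+m_n,W_n)\uparrow\lambda_k(T+m,W)$. This proves Theorem \ref{B}.\qed

\begin{proof}[Proof of Corollary \ref{CLR}]
Apply Theorem \ref{B} to $\lambda W$ with $\lambda>1$. For $m\ge0$ we obtain
\[
F_1(\lambda)\,N_0(T+m,W)\le L^{\rm cl}_{0,d}\int_1^\infty F_1'(r)
\int_{\R^d}\tr\Bigl(\frac{\lambda W}r-m\Bigr)_+^{d/2}dx\,dr .
\]
For the first claim take $m=0$ and $\gamma=0$. For the moments integrate against
$\gamma m^{\gamma-1}dm$. In both cases, with $p=\gamma+d/2$, the right side
becomes
\[
L^{\rm cl}_{\gamma,d}\,\lambda^p\int_1^\infty(1-r^{-1})r^{-p}\,dr\int\tr W^p\,dx
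=\frac{\lambda^p}{p(p-1)}\,L^{\rm cl}_{\gamma,d}\int\tr W^p\,dx .
\]
Minimizing over $\lambda$ finishes the proof.
\end{proof}

\section{The numerical values}

Any choice of $\lambda$ gives an upper bound for $C_p^{(2)}$ or $C_p^{(1)}$. We
used the following.
\begin{center}
\begin{tabular}{c|cccc}
$p$&$3/2$&$2$&$5/2$&$3$\\ \hline
$\lambda$&11&5.1&3.5&2.8\\
$C^{(2)}_p\le$&6.3657&5.2692&4.9273&4.7687\\ \hline
$\lambda$&6.7&3.5&2.6&2.15\\
$C^{(1)}_p\le$&6.0885&4.9109&4.5102&4.3076
\end{tabular}
\end{center}
Since $L^{\rm cl}_{0,3}=1/(6\pi^2)$, this gives the constant $0.1029$ in
Corollary \ref{CLR}. Lieb's constant is $0.116$.

For general $p$ and $u>0$ we have $F_2(e^u)=2(\sinh u-u)\ge u^3/3$. By Jensen's
inequality, $F_1(e^u)=u^2\int_0^1(1-t)e^{tu}dt\ge\frac12u^2e^{u/3}$. Choosing
$u=3/p$ and $u=2/(p-\frac13)$ respectively, we obtain
\[
C^{(2)}_p\le\frac{2e^3}9\cdot\frac{p^2}{p^2-1},\qquad
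C^{(1)}_p\le\frac{e^2}2\cdot\frac{(p-\frac13)^2}{p(p-1)} .
\]
Both bounds decrease in $p$, and their limits form the last column of the first
table. The second bound is below $5.14$ for $p\ge2$, while all the previous bounds
exceed $5.34$. Together with the value for $d=3$, this shows that
Corollary \ref{CLR} improves the known constant in every dimension $d\ge3$.

Finally, for $\pi=(4\pi t)^{-3/2}$ the ratio given by \eqref{heatr} is
$\frac{14}3\Gamma(\frac52)\,r^{-1/2}/c(r)$. Since $c(1/3)=1.59700\ldots$, this
ratio is less than $6.729$ at $r=1/3$.

\begin{thebibliography}{99}
\bibitem{CR} T. Carvalho Corso, T. Ried, \emph{On a variational problem related
to the Cwikel--Lieb--Rozenblum and Lieb--Thirring inequalities},
arXiv:2403.04347.
\bibitem{D} I. Daubechies, \emph{An uncertainty principle for fermions with
generalized kinetic energy}, Comm. Math. Phys. 90 (1983), 511--520.
\bibitem{F} R. L. Frank, \emph{Cwikel's theorem and the CLR inequality},
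J. Spectr. Theory 4 (2014), 1--21; arXiv:1206.3325.
\bibitem{FLS} R. L. Frank, E. H. Lieb, R. Seiringer, \emph{Number of bound states
of Schr\"odinger operators with matrix-valued potentials}, Lett. Math. Phys. 82
(2007), 107--116; arXiv:0710.1877.
\bibitem{HS} E. M. Harrell, J. Stubbe, \emph{Universal bounds and semiclassical
estimates for eigenvalues of abstract Schr\"odinger operators}, arXiv:0808.1133.
\bibitem{He} O. Hein\"avaara, \emph{Convolution comparison measures},
arXiv:2602.10373.
\bibitem{HKRV} D. Hundertmark, P. Kunstmann, T. Ried, S. Vugalter,
\emph{Cwikel's bound reloaded}, Invent. Math. 231 (2023), 111--167;
arXiv:1809.05069.
\bibitem{K} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer,
1995.
\bibitem{KM} R. Kumar, R. Meka, \emph{A non-commutative binomial theorem,
extensions, and applications}, arXiv:2611.33774.
\bibitem{L} E. H. Lieb, \emph{Bounds on the eigenvalues of the Laplace and
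Schroedinger operators}, Bull. Amer. Math. Soc. 82 (1976), 751--753; \emph{The
number of bound states of one-body Schroedinger operators and the Weyl problem},
Proc. Sympos. Pure Math. 36 (1980), 241--252.
\bibitem{MV} S. Molchanov, B. Vainberg, \emph{On general Cwikel--Lieb--Rozenblum
and Lieb--Thirring inequalities}, arXiv:0812.2968.
\bibitem{O} OpenAI, \emph{Sharp one-dimensional Lieb--Thirring constants} and
\emph{Sharp one-dimensional Lieb--Thirring inequalities for matrix potentials},
preprints, 2026, github.com/openai/math.
\bibitem{ReS} L. Read, M. R. Schulz, \emph{The sharp one-dimensional
Lieb--Thirring inequality for the sum of eigenvalues}, arXiv:2609.10478.
\bibitem{RS} G. Rozenblum, M. Solomyak, \emph{CLR-estimate for the generators of
positivity preserving and positively dominated semigroups}, St. Petersburg
Math. J. 9 (1998), 1195--1211.
\bibitem{S} J. Stubbe, \emph{Universal monotonicity of eigenvalue moments and
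sharp Lieb--Thirring inequalities}, J. Eur. Math. Soc. 12 (2010), 1347--1353;
arXiv:0810.1573.
\end{thebibliography}

\end{document}
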